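\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\heis}{\mathfrak{heis}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\qp}{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Generalized Hamiltonian structures and Goursat's classification problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the equations $u_{xy}=F(x,y,u,u_x,u_y)$ that are integrable by the method of Darboux, with no bound on the orders of their integrals. Each of them is encoded by two generalized Hamiltonian structures. Beyond the range treated by Goursat there are exactly eight types, and we describe the equations of each type.
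\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Liouville equation $u_{xy}=e^u$ can be solved in closed form because, on every solution, $u_{xx}-\frac12u_x^2$ is independent of $y$ and $u_{yy}-\frac12u_y^2$ is independent of $x$. More generally, an equation
\begin{equation}\label{eq}
u_{xy}=F(x,y,u,u_x,u_y)
\end{equation}
is called Darboux integrable if it has an integral $W(x,y,u,u_x,\dots,\qp_x^ku)$ that is independent of $y$ on solutions, and an integral $\bar W(x,y,u,u_y,\dots,\qp_y^{\bar k}u)$ that is independent of $x$. The orders $k,\bar k\geq1$ are always taken to be minimal. Goursat's problem is to find all such equations. In 1899 he solved it for $k,\bar k\leq2$ \cite{G99}, and Vessiot later explained his list by means of Lie groups of dimension at most three \cite{V}. Three classical families contain equations with integrals of arbitrarily high order: linear equations, Moutard's equations \cite{Dar}, and Goursat's equations $u_{xy}^2=4\lambda(x,y)u_xu_y$ \cite{G97}. Further examples are due to Lain\'e \cite{La}.

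In the modern theory, Darboux integrability is characterized by the termination of the Laplace sequence of the linearized equation \cite{AK,JA,ZS}. Zhiber and Sokolov used this criterion to propose a classification \cite{ZS}, which includes equations with two integrals of order three. Kaptsov then pointed out that Lain\'e's equations are missing from their list \cite{Kap}. Anderson, Fels and Vassiliou extended Vessiot's group to general Darboux integrable systems \cite{AFV}, but their theory does not say which groups belong to scalar equations \eqref{eq}. To our knowledge, no complete classification has been proved beyond Goursat's range.

We state our results in terms of the generalized Hamiltonian structures of Lorenzoni and Wang \cite{LW,W}. These are odd flows $Q$ on a super jet space with $Q^2=0$, with no skew-symmetry imposed. Wang \cite{W} classifies deformations of pairs of such flows by allowing independent changes of the odd variables and by passing to leading terms with respect to a filtration. Some steps below resemble these two devices. An equation \eqref{eq} gives rise to two odd flows of higher order. A change of odd variables puts each of them in Maurer--Cartan form, and the leading term of one of them turns out to be very rigid. Operators whose image is closed under commutators were attached to Darboux integrable equations in \cite{ZS}, and were related to odd flows by Kiselev and van de Leur \cite{KL}.

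We now state the results. All functions are complex analytic, all groups are local, and we work near generic points. Equations are considered up to the changes $x\mapsto\tilde x(x)$, $y\mapsto\tilde y(y)$, $u\mapsto\tilde u(x,y,u)$ and $x\leftrightarrow y$.

Let $\g$ be the Lie algebra of an $N$-dimensional group $G$. Let $a(x,W)$ be a $\g$-valued function whose values generate $\g$, with $a(x,0)=0$. It defines a generalized Hamiltonian structure $Q_a$ of order $N$ (Sect.\,\ref{GH}). Every $Q_a$ has \emph{depth} $0$, and we put $V_0=0$. It has depth $p\geq1$ if, after a change of $W$, we have $a=W\Lambda(x)$ and the osculating spaces
\[
V_j(x)=\big\langle\Lambda,\Lambda',\dots,\Lambda^{(j-1)}\big\rangle,\qquad j\leq p,
\]
are subalgebras of $\g$. Thus depth $p$ implies depth $p-1$.

\begin{Th}\label{A}
Let $\dim\g=p+q+1$, and let $a(x,W)$ and $\bar a(y,\bar W)$ define structures of depths $p$ and $q$. For arbitrary functions $W(x)$, $\bar W(y)$, let $g(x,y)\in G$ satisfy
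\[
g_x=a(x,W)\,g,\qquad g_y=g\,\bar a(y,\bar W),
\]
and let $u$ be the class of $g$ in the one-dimensional space $\exp V_p(x)\backslash G/\exp\bar V_q(y)$. Then $u$ is the general solution of a Darboux integrable equation \eqref{eq} with $(k,\bar k)=(p+1,q+1)$. Every Darboux integrable equation \eqref{eq} arises in this way, and it determines $\g$ up to isomorphism.
\end{Th}

The group $G$ is the Vessiot group of \cite{V,AFV}. What Theorem \ref{A} adds is the condition on the depths. For $k,\bar k\leq2$ this condition allows any generating curves $\Lambda,\bar\Lambda$, and we recover Vessiot's description. For higher orders it is very restrictive.

Denote by $\heis_{2m+1}$ the Heisenberg algebra. Denote by $\mathfrak{eng}$ the Engel algebra, with the nonzero brackets $[e_1,e_2]=e_3$, $[e_1,e_3]=e_4$. If $\n=\n_1\oplus\n_2\oplus\cdots$ is a graded Lie algebra generated by $\n_1$, then $\C h\ltimes\n$ denotes its extension by the grading element $h$.

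\begin{Th}\label{B}
Let \eqref{eq} be Darboux integrable with $k\geq\bar k$ and $k\geq3$. Then it belongs to exactly one of the following types, and each type occurs for all the indicated orders.
\[
\begin{array}{c|l|l|l}
\text{type}&\g&\text{orders}&\text{equations}\\ \hline
1&\C^{k+\bar k-1}&\text{any}&\text{linear, if }\bar k\geq2\\
2&\C h\ltimes\C^{k+\bar k-2}&\text{any}&\text{Moutard's, if }\bar k\geq2\\
3&\heis_{2k-1}&\bar k=k&\text{Goursat's}\\
4&\C h\ltimes\heis_{2k-3}&\bar k=k-1&\text{given by }\eqref{two}\\
5&\C h\ltimes(\heis_{2k-3}\oplus\C)&\bar k=k&\text{given by }\eqref{two}\\
6&\C h\ltimes\mathfrak{eng}&k=\bar k=3&\text{the single equation }\eqref{six}\\
7&\sltwo\ltimes\C^2&k=\bar k=3&\text{the single equation }\eqref{seven}\\
8&\sltwo&k=3,\ \bar k=1&\text{given by }\eqref{first}
\end{array}
\]
The equations of types 1 and 2 with $\bar k=1$ are also given by \eqref{first}.
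\end{Th}

\begin{Cor}
If $k\geq4$, then $\g$ is solvable. If $\bar k\geq2$ and $k\geq\bar k+2$, then the equation is equivalent to a linear equation or to one of Moutard's equations.
\end{Cor}

As an illustration, the equation of type 6 is
\begin{equation}\label{six}
u_{xy}=3(s+\bar s)\Big(\frac1{r^2}+\frac{s\bar s}{2r}-\frac{s^2\bar s^2}{2}\Big)+3us\bar s\Big(\frac1r+\frac54s\bar s\Big),\qquad r=x+y,
\end{equation}
where $s,\bar s$ are defined by $u_x=s^3-\frac32us^2-\frac3rs$ and $u_y=\bar s^3-\frac32u\bar s^2-\frac3r\bar s$. The equation of type 7 is
\begin{equation}\label{seven}
u_{xy}=-\frac{2s^2t^2}{u}-\frac{u}{st},\qquad t^3+u_xt+u=0,\quad s^3-u_ys+u=0.
\end{equation}
Its solutions are twice the area of the triangle formed by a chord joining two plane curves and the tangents at its ends. We make no claim that individual equations in the table are new. The new statement is that the list is complete in all orders.

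In Sect.\,\ref{Pre} we attach odd flows to an equation and prove Theorem \ref{A}. In Sect.\,\ref{Cl} we classify the structures whose depth is at least $(N-1)/2$. The corresponding equations are worked out in Sect.\,\ref{Ex}, which completes the proof of Theorem \ref{B}. Sect.\,\ref{Con} contains some final remarks.

\section{Preliminaries}\label{Pre}
\subsection{Darboux integrable equations}\label{DI}
Write $u_s=\qp_x^su$ and $\bar u_s=\qp_y^su$. We consider functions of finitely many of the variables $x,y,u,u_s,\bar u_s$. The total derivatives $D,\bar D$ commute, and
\[
D=\qp_x+\sum_{s\geq0}u_{s+1}\frac{\qp}{\qp u_s}+\sum_{s\geq1}\bar D^{s-1}(F)\frac{\qp}{\qp\bar u_s},
\]
with a symmetric formula for $\bar D$. The function $\bar D^{s-1}(F)$ depends only on $x,y,u,u_1,\bar u_1,\dots,\bar u_s$. Therefore
\begin{equation}\label{shift}
\Big[\frac{\qp}{\qp u_s},D\Big]=\frac{\qp}{\qp u_{s-1}},\qquad s\geq2.
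\end{equation}
If $\bar DI=0$, then inspection of the highest $\bar u_s$ shows that $I$ contains no $\bar u_s$ with $s\geq1$. If in addition $I$ contains no $u_s$ with $s\geq1$, then it is a function of $x$.

Fix integrals $W,\bar W$ of minimal orders, vanishing at the base point. Put $W_s=D^sW$, $\bar W_s=\bar D^s\bar W$ and
\[
z=(u,u_1,\dots,u_{k-1},\bar u_1,\dots,\bar u_{\bar k-1}),\qquad N=k+\bar k-1.
\]
Then $x,y,z,W_s,\bar W_s$ are coordinates, in which
\begin{equation}\label{AB}
D=\qp_x+A+\sum_{s\geq0}W_{s+1}\frac{\qp}{\qp W_s},\qquad
\bar D=\qp_y+B+\sum_{s\geq0}\bar W_{s+1}\frac{\qp}{\qp\bar W_s}.
\end{equation}
Here $A$ and $B$ are vector fields on the $N$-dimensional $z$-space, depending on the parameters $(x,y,W)$ and $(x,y,\bar W)$ respectively.

Every solution of $\bar DI=0$ is a function of $x$ and the $W_s$. Indeed, $\bar D$ does not involve the $W_s$, so freezing them turns $I$ into an integral of order less than $k$. The symmetric statement holds for $D$.

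\subsection{Generalized Hamiltonian structures of higher order}\label{GH}
Let $\mathcal A$ be the algebra of functions of $x,W_0=W,W_1,\dots$, and let $\theta^s=D^s\theta$ be odd variables. As in \cite{LW,W}, a generalized Hamiltonian structure is a derivation $Q$ of $\mathcal A[\theta^0,\theta^1,\dots]$ of odd degree one with $[Q,D]=0$ and $Q^2=0$. We allow explicit dependence on $x$ and require $Qx=0$. We have $QW=L\theta$ for a differential operator $L$, whose order we call the order of $Q$.

Let $\g$ and $a(x,W)$ be as in the Introduction. For $v\in\g\otimes\mathcal A$, let $R(v)$ be the right-invariant vector field $g\mapsto vg$. On the space with coordinates $(x,g,W_0,W_1,\dots)$ put
\[
D=\qp_x+R(a)+\sum_{s\geq0}W_{s+1}\frac{\qp}{\qp W_s},\qquad \nabla=D-\ad a,\qquad b=\frac{\qp a}{\qp W}.
\]
Then $[D,R(v)]=R(\nabla v)$.

\begin{Lem}\label{cyc}
The vectors $b,\nabla b,\dots,\nabla^{N-1}b$ form a basis of $\g$.
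\end{Lem}
\begin{proof}
Let $V$ be the span of all the $\nabla^jb$ over the field of functions. It suffices to show that $V=\g$. The space $V$ is stable under $\nabla$, and under $\qp/\qp W_s$ for large $s$. We have
\[
[\qp/\qp W_s,\nabla]=\qp/\qp W_{s-1}\quad(s\geq1),\qquad[\qp/\qp W_0,\nabla]=-\ad b.
\]
Hence $V$ is stable under all $\qp/\qp W_s$ and under $\ad b$. In particular, it depends only on $x$. Integrating in $W$, we see that $V$ contains $a$ and is stable under $\ad a$. So it is stable under $\qp_x$, and is a constant subspace. It contains the algebra generated by the values of $a$, which is $\g$.
\end{proof}

Define vector fields $X_j$, $j\in\mathbb Z$, by
\[
X_j=\frac{\qp}{\qp W_{-j}}\quad(j\leq0),\qquad X_j=(-1)^{j-1}R(\nabla^{j-1}b)\quad(j\geq1).
\]
They satisfy $X_{j+1}=[X_j,D]$. By Lemma \ref{cyc}, those with $j\leq N$ form a frame on the fibres $x=\mathrm{const}$. Let $\theta$ be the $1$-form on the fibres with $\theta(X_N)=1$ and $\theta(X_j)=0$ for $j<N$. Then $\theta^s=D^s\theta$ vanishes on $X_j$ for $j<N-s$, and $\theta^s(X_{N-s})=1$. So the algebra of right-invariant forms on the fibres is $\mathcal A[\theta^0,\theta^1,\dots]$.

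The de Rham differential of the fibres is therefore a generalized Hamiltonian structure $Q=Q_a$ of order $N$. If we replace the odd variables $\theta^0,\dots,\theta^{N-1}$ by the components of $\xi=(Qg)g^{-1}$, it takes the Maurer--Cartan form
\begin{equation}\label{MC}
Q\xi=\tfrac12[\xi,\xi],\qquad\nabla\xi=b\,QW.
\end{equation}

\begin{Def}
The structure $Q$ has depth $p$ if, for each $j\leq p$, the ideal generated by the $\theta^s$ with $s\leq N-1-j$ is stable under $Q$.
\end{Def}

\begin{Lem}\label{dep}
This definition agrees with the one in the Introduction. For $j\leq p$ we have $V_j=\langle b,\dots,\nabla^{j-1}b\rangle$.
\end{Lem}
\begin{proof}
By the Frobenius theorem, the $j$-th ideal is stable if and only if the $X_i$ with $i\leq j$ span an involutive distribution. This is automatic for $j\leq0$. For $j\geq1$ it means that $\langle b,\dots,\nabla^{j-1}b\rangle$ is independent of the $W_s$ and is a subalgebra.

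For $j=1$ this says that $b=\phi(x,W)\Lambda(x)$. Taking $\int_0^W\phi\,dW$ as the new $W$, we get $a=W\Lambda(x)$. If the $j$-th space is the subalgebra $V_j(x)$, then $[\Lambda,V_j]\subset V_j$, so the next space is $V_j+V_j'=V_{j+1}$. Both implications follow by induction.
\end{proof}

We may change the variable $x$, and we may multiply $\Lambda$ by a function of $x$, which rescales $W$. We may also replace $\Lambda$ by $\Ad_\gamma\Lambda$, where
\begin{equation}\label{gauge}
\gamma^{-1}\gamma'=f(x)\Lambda(x),\qquad\gamma(x_0)=1.
\end{equation}
This \emph{gauge transformation} is the substitution $g\mapsto\gamma g$, $W\mapsto W+f$. It sends $V_j$ to $\Ad_\gamma V_j$ for $j\leq p$. The new curve again generates $\g$, because $\gamma$ lies in the subgroup that this curve generates. None of these operations changes the equation in Theorem \ref{A}.

\subsection{Formulation of the classification problem}
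The next two propositions prove Theorem \ref{A}.

\begin{Prop}\label{con}
Two structures of depths $p,q$ with the same Lie algebra of dimension $N=p+q+1$ define a Darboux integrable equation with $(k,\bar k)=(p+1,q+1)$. The equation determines $\g$.
\end{Prop}
\begin{proof}
Consider the space with coordinates $x,y,g,W_s,\bar W_s$. It carries commuting derivations $D,\bar D$ with $Dg=ag$ and $\bar Dg=g\bar a$. It also carries the fields $X_i$ and their analogues $\bar X_j$, which are built from left-invariant fields. The fields $D,X_i$ commute with $\bar D,\bar X_j$. Let $\mathcal D_{ij}$ be the span of the $X_{i'}$ and $\bar X_{j'}$ with $i'\leq i$ and $j'\leq j$.

For $0\leq j\leq N$, the fields $\bar X_1,\dots,\bar X_j$ span a $j$-dimensional subspace of $\g$, under the identification of tangent spaces by $R$. This subspace is $\nabla$-stable. The vector $b$ is cyclic in the quotient, so $X_1,\dots,X_{N-j}$ are independent modulo this subspace. Hence $\mathcal D_{pq}$ has corank one in the tangent space to the fibres $x,y=\mathrm{const}$, and each of $X_{p+1}$, $\bar X_{q+1}$ is transversal to it.

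By Lemma \ref{dep}, the distribution $\mathcal D_{pq}$ is involutive. Its first integral $u(x,y,g)$ is the double coset of $g$. Put $u_s=D^su$ and $\bar u_s=\bar D^su$. From $X_iD=DX_i+X_{i+1}$ we obtain
\[
\mathcal D_{p-s,q}\,u_s=0,\qquad X_{p+1-s}\,u_s=X_{p+1}u\neq0,
\]
and similarly for $\bar u_s$. By triangularity, the functions $x,y,u,u_1,\dots,u_s,\bar u_1,\dots,\bar u_t$ form a complete system of independent first integrals of $\mathcal D_{p-s,q-t}$. In particular, $x,y,u,u_s,\bar u_s$ are coordinates on our space.

The function $D\bar Du$ is annihilated by $\mathcal D_{p-1,q-1}$, so it has the form $F(x,y,u,u_1,\bar u_1)$. Our space is thus the infinite prolongation of an equation \eqref{eq}. The function $W$ is annihilated by $\bar D$ and $\mathcal D_{-1,q}$, but not by $X_0$. So it is an integral of order $p+1$.

Suppose that $\bar DI=0$. Then $\bar X_jI=0$ for $j\ll0$, and hence for all $j$. So $I$ is a function of $x$ and the $W_s$, which shows that $k=p+1$. In the same way $\bar k=q+1$.

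Finally, consider the vector fields that annihilate all integrals of both families and commute with $\bar D$. They are the fields $R(v)$ with $\bar Dv=0$. Their restrictions to a common level set of the integrals form a Lie algebra isomorphic to $\g$.
\end{proof}

\begin{Prop}
Every Darboux integrable equation \eqref{eq} is obtained from Proposition \ref{con}.
\end{Prop}
\begin{proof}
By \eqref{AB}, the fields $\qp_x+A$ and $\qp_y+B$ commute for all values of $W,\bar W$. Rectify the pair with $W=\bar W=0$ by a change $z\mapsto\tilde z(x,y,z)$. Then $A$ and $B$ vanish at $W=0$ and $\bar W=0$ respectively. Commutativity now shows that $A$ is independent of $y$, that $B$ is independent of $x$, and that
\[
[A(x,W),B(y,\bar W)]=0.
\]

The Lie algebra generated by the fields $A(x,W)$ is transitive at a generic point. Otherwise there would be a non-constant function $I(\tilde z)$ with $DI=0$, contrary to Sect.\,\ref{DI}. The same holds for $B$. If two transitive Lie algebras of vector fields commute, then a field of either algebra that vanishes at a point vanishes identically. So they are the algebras of right-invariant and left-invariant fields of an $N$-dimensional local group $G$. We obtain $Dg=a(x,W)g$ and $\bar Dg=g\bar a(y,\bar W)$, where each of $a,\bar a$ generates $\g$.

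The fields $X_i$ with $i\leq0$ span the same distribution as the $\qp/\qp u_s$ with $s\geq k$. By \eqref{shift}, for $j\leq k-1$ the fields $X_i$ with $i\leq j$ span the same distribution as the $\qp/\qp u_s$ with $s\geq k-j$. These distributions are involutive, so $Q_a$ has depth $k-1$. Likewise $Q_{\bar a}$ has depth $\bar k-1$. The distribution $\mathcal D_{k-1,\bar k-1}$ is spanned by all $\qp/\qp u_s$ and $\qp/\qp\bar u_s$ with $s\geq1$, so its first integral is $u$.
\end{proof}

If $p\geq q$, then $N\leq2p+1$. The main step in Goursat's problem is therefore to find all structures of depth $p\geq2$ and order $N\leq2p+1$.

\section{Classification of generalized Hamiltonian structures of large depth}\label{Cl}
Throughout this section the curve $\Lambda(x)$ generates $\g$. We say that it has depth $p$ if $V_1,\dots,V_p$ are subalgebras. Both properties pass to quotients of $\g$. We write
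\[
\Lambda_j=\Lambda^{(j-1)},\qquad c_m=[\Lambda_m,\Lambda_{m+1}].
\]
If $p\geq2$ and $N\geq2$, then $V_2$ is a two-dimensional subalgebra, and
\begin{equation}\label{tri}
c_1=[\Lambda,\Lambda']=\kappa\Lambda'+\kappa_0\Lambda.
\end{equation}
We shall distinguish three cases: $\kappa=\kappa_0=0$; $\kappa\neq0$; and $\kappa=0$, $\kappa_0\neq0$.

\subsection{Osculating flags}
The identity $[\Lambda_i,\Lambda_{j+1}]=[\Lambda_i,\Lambda_j]'-[\Lambda_{i+1},\Lambda_j]$ gives, by induction on $j-i$,
\begin{equation}\label{br}
[\Lambda_i,\Lambda_j]=\sum_{2m+1\leq i+j}n_{ijm}\,c_m^{(i+j-2m-1)},
\end{equation}
where $n_{ijm}$ are integers and $n_{ijm}=\pm1$ for $i+j=2m+1$. The same formula holds with the bracket replaced by any constant skew form.

\begin{Lem}\label{form}
Let $\omega$ be a nonzero skew form on the linear span of a curve $\Lambda$. Then there is a smallest $m$ with $\omega(\Lambda_m,\Lambda_{m+1})\neq0$. For this $m$ we have $\dim V_{2m}=2m$, and $\omega$ is non-degenerate on $V_{2m}$.
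\end{Lem}
\begin{proof}
Such an $m$ exists by \eqref{br}. By the same formula, $\omega(\Lambda_i,\Lambda_j)$ vanishes for $i+j\leq2m$ and is nonzero for $i+j=2m+1$. So the Gram matrix of $\Lambda_1,\dots,\Lambda_{2m}$ is invertible.
\end{proof}

\begin{Lem}\label{nil}
Suppose that $\g$ is nilpotent and non-abelian, and that $\Lambda$ has depth $p$. Then $\dim\g/[\g,\g]\geq2p$.
\end{Lem}
\begin{proof}
Passing to a quotient, we may assume that $[\g,\g]=\C Z$ is central. The bracket is then $\omega Z$, where $\omega$ is a nonzero skew form on $\g/\C Z$. The image of $\Lambda$ spans this space. Take $m$ as in Lemma \ref{form}, so that $V_{2m}$ embeds in $\g/\C Z$. If $m<p$, then $Z\in\C c_m\subset V_{m+1}\subset V_{2m}$, which is impossible. Hence $m\geq p$.
\end{proof}

\begin{Lem}\label{adn}
If $c_1=0$, then $\ad\Lambda(x)$ is nilpotent. If moreover $\g$ is solvable, then $\g$ is nilpotent.
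\end{Lem}
\begin{proof}
Consider the Lie algebra generated by $\qp_x$ and the $\g$-valued function $\Lambda$. The derivation $(\ad\Lambda)$ satisfies $(\ad\Lambda)\Lambda=0$ and $(\ad\Lambda)^2\qp_x=-c_1=0$. So it is locally nilpotent on this algebra. The span of the iterated brackets of the $\Lambda_j$ is stable under $\qp_x$, so it is a constant subalgebra, and equals $\g$. This proves the first claim.

If $\g$ is solvable, then by Lie's theorem the eigenvalues of the adjoint representation are characters of $\g$. They vanish on the generators, so they are zero.
\end{proof}

\subsection{The case of commuting tangent lines}
We first study the leading term of \eqref{MC} with respect to the osculating filtration.

\begin{Prop}\label{lead}
Suppose that $\Lambda$ spans $\g$ linearly, that $c_1=0$, and that $c_m\in V_{2m}$ for all $m$. Then $\g$ is abelian.
\end{Prop}
\begin{proof}
Suppose not. Put $V_j=0$ for $j\leq0$, and let $w$ be the largest integer such that
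\[
[V_i,V_j]\subset V_{i+j-w}\qquad\text{for all }i,j.
\]
By \eqref{br} we have $w\geq1$. Fix a generic $x$, and let $\fl=\bigoplus_jV_j/V_{j-1}$, with the $j$-th summand in degree $j-w$. This is a graded Lie algebra, and its Chevalley--Eilenberg differential is the leading term of $Q\xi$. It is non-abelian by the maximality of $w$.

Let $\lambda_1,\dots,\lambda_N$ be the classes of $\Lambda_1,\dots,\Lambda_N$. Differentiation in $x$ induces maps $V_j/V_{j-1}\to V_{j+1}/V_j$ that are linear over functions. They define a derivation $T$ of $\fl$ with $T\lambda_j=\lambda_{j+1}$ and $T\lambda_N=0$. Since $T$ is a single Jordan block, the only nonzero $T$-stable subspaces are
\[
\fl_{\geq j}=\langle\lambda_j,\dots,\lambda_N\rangle.
\]

The radical of $\fl$ is $T$-stable. If the semisimple quotient is nonzero, then $T$ acts on it as an inner derivation with one-dimensional kernel. The quotient then has rank one and is $\sltwo$. The images of $\lambda_1,\lambda_2$ in it are independent and commute, which is impossible. Hence $\fl$ is solvable.

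The solvable algebra $\C T\ltimes\fl$ is generated by $T$ and $\lambda_1$. Both are ad-nilpotent, the second one because $[\lambda_1,[\lambda_1,T]]=0$. So this algebra is nilpotent. By Engel's theorem it preserves a complete flag in $\fl$ and acts by zero on the quotients. This flag must be $(\fl_{\geq j})$, and thus $[\lambda_1,\lambda_j]\in\fl_{\geq j+1}$.

On the other hand, $[\lambda_1,\lambda_j]$ is a multiple of $\lambda_{j+1-w}$, and $w\geq1$. So $\lambda_1$ is central. The centre is $T$-stable, hence $\fl$ is abelian, a contradiction.
\end{proof}

\begin{Lem}\label{hyp}
Suppose that $\g$ is non-abelian, that $\Lambda$ has depth $p$, that $N\leq2p+1$, and that $c_1=0$. Then $N=2p+1$. After a gauge transformation, $\Lambda$ spans a hyperplane $C=\ker\psi$ on which the form $\psi([\cdot,\cdot])$ is non-degenerate.
\end{Lem}
\begin{proof}
Let $C$ be the linear span of $\Lambda$, and suppose first that $C\neq\g$. Then $C$ is not a subalgebra. So there is $\psi\in\g^*$ vanishing on $C$ such that $\omega=\psi([\cdot,\cdot])$ is nonzero on $C$. For $m<p$ we have $c_m\in V_{m+1}\subset C$, and hence $\omega(\Lambda_m,\Lambda_{m+1})=0$. By Lemma \ref{form}, $\omega$ has rank at least $2p$ on $C$. Since $\dim C<N\leq2p+1$, the assertion follows.

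Now let $C=\g$. By Proposition \ref{lead}, $c_m\notin V_{2m}$ for some $m$. This is impossible for $m<p$, since then $c_m\in V_{m+1}$. It is also impossible for $2m\geq N$. So $m=p$ and $N=2p+1$. Formula \eqref{br} gives
\[
[\Lambda,V_{2p-1}]\subset V_{2p-1},\qquad[\Lambda,\Lambda_{2p}]\equiv\pm c_p\not\equiv0\pmod{V_{2p}}.
\]
Hence there is a function $f(x)$ such that $V_{2p}$ is stable under $\qp_x+f\ad\Lambda$. With $\gamma$ as in \eqref{gauge}, the hyperplane $\Ad_\gamma V_{2p}$ is constant and contains the new curve. The new curve still has $c_1=0$, so we are back in the first case.
\end{proof}

In the language of control theory, the last step selects an abnormal extremal, as in the theory of rank two distributions of Doubrov and Zelenko \cite{DZ}.

\begin{Prop}\label{I}
Suppose that $\Lambda$ has depth $p$, that $N\leq2p+1$, and that $c_1=0$. Then one of the following holds.
\begin{enumerate}
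\item The algebra $\g$ is abelian, and $\Lambda$ is any curve that spans it.
\item We have $\g=\heis_{2p+1}=C\oplus\C Z$, with $[v,v']=\omega(v,v')Z$ on $C$. Up to gauge, $\Lambda$ is a curve spanning $C$ whose osculating $p$-planes are Lagrangian.
\end{enumerate}
All such curves have depth $p$.
\end{Prop}
\begin{proof}
Suppose that $\g$ has a simple quotient $\mathfrak s$. Lemma \ref{hyp} applies to the image of $\Lambda$ in $\mathfrak s$. It gives a linear form on $\mathfrak s$ with one-dimensional stabilizer, so $\mathfrak s$ has rank one. But in $\sltwo$ the relation $[\Lambda,\Lambda']=0$ forces $\Lambda$ to have constant direction, and then it does not generate.

So $\g$ is solvable, and it is nilpotent by Lemma \ref{adn}. If it is non-abelian, then Lemma \ref{nil} shows that $[\g,\g]$ is one-dimensional, and hence central. By Lemma \ref{hyp}, $\g$ is a Heisenberg algebra and $C$ is a complement to its centre. A subspace of $C$ is a subalgebra exactly when it is isotropic.
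\end{proof}

\subsection{The case of non-commuting tangent lines}
For a curve $e(x)$, we denote its osculating spaces by $U_j=\langle e,\dots,e^{(j-1)}\rangle$.

\begin{Prop}\label{II}
Suppose that $\Lambda$ has depth $p\geq2$ and that $\kappa\neq0$ in \eqref{tri}. Then $\g=\C h\ltimes\n$, where $\n$ is graded and generated by $\n_1$. After rescaling,
\begin{equation}\label{hor}
\Lambda=\Ad_{\gamma_0}h,\qquad\gamma_0^{-1}\gamma_0'=-e(x),\qquad\gamma_0(x)\in\exp\n,
\end{equation}
where $e(x)$ spans $\n_1$ and $U_{p-1}$ is abelian. Conversely, every such curve has depth $p$, and $V_p=\Ad_{\gamma_0}(\C h+U_{p-1})$.

If moreover $N\leq2p+1$, then $\n$ is abelian, or $\heis_{2p-1}$, or $\heis_{2p-1}\oplus\C$, or else $p=2$ and $\n=\mathfrak{eng}$.
\end{Prop}
\begin{proof}
Rescale $\Lambda$ so that $\kappa=1$, and put $E=\Lambda'+\kappa_0\Lambda$. Then $[\Lambda,E]=E$ and $\Lambda'=[\Lambda,E]-\kappa_0\Lambda$. By the second identity, the eigenvalues of $\ad\Lambda$ are constant multiples of $\exp(-\int\kappa_0\,dx)$. By the first, one of them equals $1$ for all $x$. Hence $\kappa_0=0$.

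Solve $\gamma_0'\gamma_0^{-1}=-E$ with $\gamma_0(x_0)=1$. Then $h=\Ad_{\gamma_0}^{-1}\Lambda$ is constant, and $e=\Ad_{\gamma_0}^{-1}E$ satisfies $[h,e]=e$. The values of $e$ generate a subalgebra $\n$, which is positively graded by $\ad h$. We have $\gamma_0\in\exp\n$, so $\Lambda\in h+\n$ and $\g=\C h\ltimes\n$. Conversely, the algebra generated by a curve \eqref{hor} contains $\gamma_0'\gamma_0^{-1}=-\Lambda'$, hence also $h$ and $e(x)$. So it is all of $\g$.

The space $\Ad_{\gamma_0}^{-1}V_j$ is spanned by $(\qp_x-\ad e)^ih$ with $i<j$. For $j=2$ it is $\C h+U_1$. If it equals $\C h+U_{j-1}$ with $U_{j-1}$ abelian, then the next space is $\C h+U_j$. Since $[U_j,U_j]\subset\n_2$, this space is a subalgebra exactly when $U_j$ is abelian. This proves the first part.

Now let $\dim\n\leq2p$, and suppose that $\n$ is non-abelian. Each nonzero linear form on $\n_2$, composed with the bracket, gives a nonzero skew form on $\n_1$ that vanishes on $U_{p-1}$. By Lemma \ref{form}, its rank is at least $2p-2$. Thus $\dim\n_1\geq2p-2$ and $\dim[\n,\n]\leq2$.

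If $\dim\n_2=2$, then $\dim\n_1=2p-2$, and we obtain a two-dimensional space of skew forms whose nonzero members are all non-degenerate. This is impossible, since the Pfaffian has a nontrivial zero. So $\n_2=\C Z$, and the bracket on $\n_1$ is $\omega Z$.

If $\n_3=0$, then $\dim\n_1$ is $2p-2$ or $2p-1$, and $\omega$ has rank $2p-2$. This gives $\heis_{2p-1}$ and $\heis_{2p-1}\oplus\C$. If $\n_3\neq0$, then $\dim\n_3=1$ and $\omega$ is non-degenerate. The map $\ad Z\colon\n_1\to\n_3$ is a nonzero linear form $\mu$, and the Jacobi identity reads $\omega\wedge\mu=0$. This forces $\dim\n_1=2$, so $p=2$ and $\n=\mathfrak{eng}$.
\end{proof}

We regard $\sltwo\ltimes\C^2$ as the algebra of area-preserving affine vector fields on the plane.

\begin{Prop}\label{III}
Suppose that $\Lambda$ has depth $p\geq2$, that $N\leq2p+1$, and that $\kappa=0$, $\kappa_0\neq0$. Then one of the following holds.
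\begin{enumerate}
\item We have $\g=\sltwo$, and $\Lambda$ parametrizes the conic of nilpotent directions.
\item We have $p=2$ and $\g=\sltwo\ltimes\C^2$. After rescaling, $\Lambda$ is the vector field
\begin{equation}\label{shear}
v\mapsto\det(P',v-P)\,P'
\end{equation}
for a plane curve $P(x)$ that is not a straight line.
\end{enumerate}
All such curves have depth $2$. In case (2), $V_2(x)$ is the stabilizer of the point $P(x)$ together with the tangent line at this point.
\end{Prop}
\begin{proof}
Rescale $\Lambda$ so that $[\Lambda_1,\Lambda_2]=\Lambda_1$. Then $\Lambda\in[\g,\g]$, so $\g$ is perfect. Differentiation gives $[\Lambda_1,\Lambda_3]=\Lambda_2$.

Let $p\geq3$. The derived algebra of $V_3$ contains $\Lambda_2$, which is not ad-nilpotent on $V_3$. So $V_3$ is not solvable, and $V_3\cong\sltwo$. The operator $\ad\Lambda_2$ is traceless on $V_3$, whence $[\Lambda_2,\Lambda_3]\equiv\Lambda_3\pmod{V_2}$. Differentiating once more, we get
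\[
[\Lambda_1,\Lambda_4]\equiv0,\qquad[\Lambda_2,\Lambda_4]\equiv\Lambda_4\pmod{V_3}.
\]
Now $\Lambda_1$ lowers the eigenvalues of $\ad\Lambda_2$. In the finite-dimensional $\sltwo$-module $\g/V_3$, a vector of positive weight that is killed by the lowering operator is zero. Hence $V_4=V_3$. So $V_3$ is constant, and $\g=V_3=\sltwo$.

Let $p=2$. By the Levi decomposition, the only nonzero perfect Lie algebras of dimension at most $5$ are $\sltwo$ and $\sltwo\ltimes\C^2$. In $\sltwo$, the relation $[\Lambda,\Lambda']=\Lambda$ shows that $\Lambda$ is nilpotent, which gives (1). The tangent planes of the nilpotent cone are Borel subalgebras, so this curve has depth $2$.

In $\sltwo\ltimes\C^2$, the linear part of $\Lambda$ is nilpotent and nonzero, and the linear part of $\Lambda'$ has eigenvalues $\pm\frac12$. So the field $\Lambda'$ has a unique zero $P(x)$. Evaluate $[\Lambda,\Lambda']=\Lambda$ at $P$. It shows that $\Lambda(P)$, if nonzero, is an eigenvector of the linear part of $\Lambda'$ with eigenvalue $1$ or $-1$. Hence $\Lambda(P)=0$.

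Differentiating this identity, we find that the linear part of $\Lambda$ kills $P'$. The point $P$ is not constant, and the direction of $P'$ is not constant, because $\Lambda$ generates $\g$. This gives \eqref{shear}.

Conversely, the field \eqref{shear} and its $x$-derivative span the stabilizer of $P$ and of the tangent line at $P$. The linear parts of the fields \eqref{shear} generate $\sltwo$. These fields have no common zero, so they do not lie in a Levi subalgebra, and they generate $\g$.
\end{proof}

\subsection{Classification of pairs}\label{pairs}
Let $p=k-1\geq2$ and $q=\bar k-1\leq p$, so that $N=p+q+1\leq2p+1$. Propositions \ref{I}, \ref{II} and \ref{III} give the eight Lie algebras of Theorem \ref{B} and describe the first structure. In each case the value of $N$ determines $q$, and we obtain the orders in the table. The algebras are pairwise non-isomorphic, so the types are disjoint by Theorem \ref{A}.

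It remains to describe the second structure. If $q=0$, then $\bar a$ is any generating function. If $q=1$, then $\bar\Lambda$ is any generating curve. Let $q\geq2$.

In type 1 the curve $\bar\Lambda$ is any spanning curve. In types 3 and 7 we have $q=p$, so Propositions \ref{I} and \ref{III} apply to $\bar\Lambda$. In types 2, 4, 5 and 6 the algebra $\g$ is solvable and not nilpotent. Lemma \ref{adn} then excludes the first case of \eqref{tri}, and the third case is excluded since $\g$ is not perfect. So $\bar\Lambda$ has the form \eqref{hor}, with some grading element $\bar h$.

Both $h$ and $\bar h$ act as the identity on $\n/[\n,\n]$, where $\n=[\g,\g]$. Hence $\bar h\in h+\n$. Since $\ad h$ has positive eigenvalues on $\n$, the element $\bar h$ is conjugate to $h$ under $\exp\n$. A constant conjugation of $\bar a$ is absorbed by a right translation of $g$, so we may take $\bar h=h$.

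All types occur. For types 3, 4 and 5 we need a curve spanning a symplectic space $\C^{2m}$ whose osculating $m$-planes are Lagrangian. The curve $(x^i/i!)_{0\leq i<2m}$ has this property for $\omega(v,v')=\sum_i(-1)^iv_iv'_{2m-1-i}$. In type 5 we append the coordinate $x^{2m}$ along the kernel of $\omega$. The existence of suitable curves in the other types is clear, and in all cases we may take $\bar a(y,\bar W)=a(y,\bar W)$.

\section{Examples}\label{Ex}
We now write down the equations of each type. In Theorem \ref{A} we have $g=g_1(x)g_2(y)$, where $g_1'=ag_1$ and $g_2'=g_2\bar a$.

\subsection{Equations with an integral of first order}
Let $\bar k=1$, so that we are in type 1, 2 or 8. Then $u$ is a coordinate on the one-dimensional space $\exp V_{N-1}(x)\backslash G$. The group $G$ acts on this space by translations, by affine maps, or by projective maps respectively. Hence
\begin{equation}\label{first}
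u_y=\sum_{i=1}^N\bar a_i(y,\bar W)\,\chi_i(x,u),
\end{equation}
where the system $(\chi_i)$ is
\[
\big(\psi_1(x),\dots,\psi_N(x)\big),\qquad\big(u,\psi_1(x),\dots,\psi_{N-1}(x)\big),\qquad\text{or}\qquad(1,u,u^2).
\]
The $\psi_i$ are arbitrary linearly independent functions, and the $\bar a_i$ are the components of $\bar a$. The equation is obtained by differentiating \eqref{first} in $x$ and eliminating $\bar W$. From now on $\bar k\geq2$.

\subsection{Linear equations and Goursat's equations}
In type 1 we get Darboux's formula
\[
u=\det\Big(\Lambda,\dots,\Lambda^{(p-1)},\bar\Lambda,\dots,\bar\Lambda^{(q-1)},\ \int W\Lambda\,dx+\int\bar W\bar\Lambda\,dy\Big).
\]
The functions $u,u_x,u_y,u_{xy}$ are linear forms in $g$, so the equation is linear.

In type 3, any two complements to the centre are conjugate. So we may assume that both curves lie in the same hyperplane $C$. Write $g=\exp(\alpha+\bar\alpha+\zeta Z)$ with $\alpha\in V_p(x)$ and $\bar\alpha\in\bar V_p(y)$. Then
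\[
u=\zeta-\tfrac12\omega(\alpha,\bar\alpha).
\]
Let $c$ be the coefficient of $\Lambda_p$ in $\alpha$, and define $\bar c$ similarly. Since $u$ is invariant under $\Lambda$ and $\bar\Lambda$, we may differentiate at fixed $g$. Then $\qp_x\alpha=-\qp_x\bar\alpha\in\bar V_p$, and
\[
u_x=\tfrac12\omega(\alpha,\qp_x\alpha)=\tfrac12\omega(\Lambda_p,\Lambda_{p+1})\,c^2.
\]
In the same way $u_y$ is proportional to $\bar c^{\,2}$. The vector $\qp_y\alpha$ is proportional to $\bar c$, with a factor depending only on $x,y$. Hence $u_{xy}^2=4\lambda(x,y)u_xu_y$, which is Goursat's equation.

\subsection{Equations with a dilation}
Consider types 2, 4, 5 and 6. With the notation of \eqref{hor}, write $g_1^{-1}\gamma_0=\gamma\exp(\rho h)$, where $\gamma(x)\in\exp\n$ and $\rho'=-W$. Define $\bar\gamma(y)$ from $g_2\bar\gamma_0$ in the same way. Then
\begin{equation}\label{quad}
\gamma^{-1}\gamma'=\varphi(x)\,e(x),\qquad\bar\gamma^{-1}\bar\gamma'=\bar\varphi(y)\,\bar e(y),
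\end{equation}
where $\varphi=-\exp\rho$ and $\bar\varphi$ are arbitrary functions. These equations are solved by quadratures. The solution $u$ is the function of $\gamma^{-1}\bar\gamma$ that is invariant under $\exp U_{p-1}$ on the left, under $\exp\bar U_{q-1}$ on the right, and under dilations.

When $q=1$, the curve $\bar\Lambda$ is arbitrary. After rescaling it still equals $\Ad_{\bar\gamma_0}h$, but $\bar\gamma_0^{-1}\bar\gamma_0'$ may have a component in $\n_2$. This affects only type 4 with $k=3$. There one adds the term $\bar\varphi^2\mu(y)Z$ to the second equation of \eqref{quad}, with an arbitrary function $\mu$.

In type 2, evaluate on $\bar\gamma-\gamma$ the linear forms that annihilate $U_p+\bar U_{q-1}$ and $U_{p-1}+\bar U_q$. The results $z_1,z_2$ satisfy
\[
\qp_xz_1=a_1z_1+b_1z_2,\qquad\qp_yz_2=a_2z_2+b_2z_1,
\]
with coefficients depending only on $x,y$. So $u=\log(z_1/z_2)$ satisfies Moutard's equation
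\[
u_{xy}=(a_1+b_1e^{-u})_y-(a_2+b_2e^{u})_x.
\]

In types 4 and 5, the data are two curves $e(x)$, $\bar e(y)$ spanning $\n_1$, such that $U_{p-1}$ and $\bar U_{q-1}$ are isotropic for $\omega$. The sum $U_{p-1}+\bar U_{q-1}$ is a hyperplane in $\n_1$. Choose a vector $\nu(x,y)$ transversal to it, and write
\[
\gamma^{-1}\bar\gamma=\exp(\alpha+\ell\nu+\bar\alpha+\zeta Z),\qquad\alpha\in U_{p-1},\quad\bar\alpha\in\bar U_{q-1},\quad\ell\in\C.
\]
Factoring out $\exp\alpha$ on the left and $\exp\bar\alpha$ on the right, we obtain the general solution
\begin{equation}\label{two}
u=\frac{2\zeta-\omega(\alpha,\bar\alpha)-\ell\,\omega(\alpha-\bar\alpha,\nu)}{2\ell^2}.
\end{equation}

\subsection{The two isolated equations}
In type 6, realize $\mathfrak{eng}$ on the $(t,w)$-plane by $e_1=\qp_t$ and $e_2=3t^2\qp_w$. The dilations are $(t,w)\mapsto(\lambda t,\lambda^3w)$. By \eqref{quad}, only the directions of $e$ and $\bar e$ matter. After changing $x$ and $y$ we may therefore take $e=e_1+xe_2$ and $\bar e=e_1-ye_2$. In particular, the equation is unique.

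The algebra $\C h+\C e$ is the stabilizer of the cubic $w=xt^3$. Let $w=f(t)$ be the image of this cubic under $\gamma(x)$, and let $w=\bar f(t)$ be the image of $w=-yt^3$ under $\bar\gamma(y)$. By \eqref{quad},
\[
\qp_xf=(t-\tau(x))^3,\qquad\qp_y\bar f=-(t-\bar\tau(y))^3,
\]
with arbitrary functions $\tau,\bar\tau$. Write
\[
f-\bar f=r(t-m_1)^3+3m_2(t-m_1)-m_3,\qquad r=x+y.
\]
The invariant of the pair of cubics is $u=m_3m_2^{-3/2}$. With $\sigma=\tau-m_1$ we find
\[
\qp_xm_1=\sigma/r,\qquad\qp_xm_2=\sigma^2,\qquad\qp_xm_3=\sigma^3-3m_2\sigma/r,
\]
and the same formulas hold in $y$ with $\bar\sigma=\bar\tau-m_1$. For $s=\sigma/\sqrt{m_2}$ and $\bar s=\bar\sigma/\sqrt{m_2}$ they give
\[
u_x=s^3-\tfrac32us^2-\frac{3s}r,\qquad u_y=\bar s^3-\tfrac32u\bar s^2-\frac{3\bar s}r,\qquad s_y=-\frac{\bar s}r-\tfrac12s\bar s^2.
\]
Differentiating the first identity in $y$, we obtain \eqref{six}.

In type 7, choose $x$ so that $\det(P',P'')=1$, and put $\Gamma(x)=g_1^{-1}P$. The field \eqref{shear} vanishes at $P$, and its linear part sends $P'$ to $0$ and $P''$ to $P'$. It follows that $\det(\Gamma',\Gamma'')=1$, and that the equiaffine curvature of $\Gamma$ differs from that of $P$ by $\pm W$. Thus $\Gamma$ is an arbitrary curve parametrized by equiaffine arc length, and so is $\bar\Gamma(y)=g_2\bar P$. Again the equation is unique.

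The invariant of the two points with their tangent lines is $u=\Delta_1\Delta_2/\Delta$, where
\[
\Delta_1=\det(\Gamma',\bar\Gamma-\Gamma),\qquad\Delta_2=\det(\bar\Gamma-\Gamma,\bar\Gamma'),\qquad\Delta=\det(\Gamma',\bar\Gamma').
\]
Put $s=\Delta_1/\Delta$ and $t=\Delta_2/\Delta$. We have $\qp_y\Delta_1=-\qp_x\Delta_2=\Delta$, and the Pl\"ucker relation gives $s_x=-t/\Delta$ and $t_y=s/\Delta$. Since $u=st\Delta$, we get
\[
u_x=-t^2-\frac ut,\qquad u_y=s^2+\frac us,\qquad t_y=\frac{s^2t}{u}.
\]
Differentiating the first identity in $y$ yields \eqref{seven}. Together with Sect.\,\ref{pairs}, this completes the proof of Theorem \ref{B}.

\section{Conclusion}\label{Con}
A Darboux integrable equation \eqref{eq} is determined by two generalized Hamiltonian structures with a common Lie algebra of dimension $N$, whose depths add up to $N-1$. One of the two depths is therefore at least $(N-1)/2$, and this inequality alone leads to the list of Theorem \ref{B}. Most of the Lie algebras in the list carry no invariant metric, so the corresponding odd flows are not Hamiltonian in the usual sense.

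Our classification is local and over $\C$, and we have not listed real forms. Types 1--5 and 8 depend on arbitrary functions, and different choices of these functions may give equivalent equations. We have not reduced them to an irredundant normal form.

It is natural to ask for the same result for general hyperbolic equations of second order in the plane, up to contact transformations. There the characteristics need not preserve the independent variables. We expect the osculating flags of subalgebras to be replaced by Goursat flags of invariant distributions on $G$.

\end{document}
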